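\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\FK}{\widehat{1_K}}

\begin{document}

\title[Discrepancy for congruent copies of a convex region]{Irregularities of distribution for congruent copies of an arbitrary convex region}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the discrepancy of any planar point set with respect to the congruent copies of any large convex region is at least a fixed power of the area of the region.
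\end{abstract}

\maketitle

\section{Introduction}
\subsection{Statement of main results}
Let $K\subset\RR^2$ be a \emph{convex region}, that is, a compact convex set with nonempty interior. We denote its area by $x$ and its diameter by $L$. By a \emph{configuration} $\cP$ we mean $N$ points of the square $Q=[0,\sqrt N)^2$, not necessarily distinct, extended periodically to the plane. Here $N\ge1$ is arbitrary. A configuration has density one, and we study the quantity $D(\cP,K)\ge0$ given by
\begin{equation*}
D(\cP,K)^2:=\frac1{2\pi N}\int_0^{2\pi}\int_Q\big(\#(\cP\cap(R_\theta K+y))-x\big)^2\,dy\,d\theta,
\end{equation*}
where $R_\theta$ is the rotation by $\theta$.

The classical lower bounds allow $K$ to be \emph{contracted} as well as moved. Following the work of Schmidt \cite{S} on discs, Beck \cite{B1} proved that if $K$ contains a unit disc, then every point set has discrepancy $\gg\sqrt L$ in some contracted, rotated and translated copy of $K$ (see also \cite{BC}). Montgomery \cite[Chapter 6]{Mo} obtained results of the same kind, and showed that for discs two radii are enough. Brandolini and Travaglini \cite{BT} studied what happens when the rotations are dropped and the contractions are kept.

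Contractions are used because the Fourier transform $\FK$ may be very small on whole circles, and these circles might carry almost all of the spectrum of $\cP$. This difficulty occurs for discs, and also for regions of a very different nature, such as squares and long rectangles. It leads to the following basic question.

\begin{question}\label{question}
Can the contractions be dispensed with? That is, does $\inf_{\cP}D(\cP,K)$ tend to infinity with the area of $K$, whatever the shape of $K$?
\end{question}

We know of no earlier lower bound that tends to infinity for all convex regions. Our main theorem answers the question with a power of the area.

\begin{theorem}\label{main1}
For every $\epsilon>0$ there is $x_0(\epsilon)$ such that
$$D(\cP,K)\ge x^{1/22-\epsilon}$$
for every configuration $\cP$ and every convex region $K$ of area $x\ge x_0(\epsilon)$.
\end{theorem}

No assumption is made on the smoothness or the eccentricity of $K$, or on the spacing of $\cP$. The exponent improves when the eccentricity or the spacing is controlled.

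\begin{theorem}\label{main2}
Let $\cP$ be a configuration and $K$ a convex region.
\begin{enumerate}
\item If $L^2\le Ex$ and $x\ge x_0(\epsilon,E)$, then $D(\cP,K)\ge x^{1/10-\epsilon}$.
\item If each unit disc contains at most $H$ points of $\cP$ and $x\ge x_0$, then $D(\cP,K)\ge c(H)x^{1/6}$, where $c(H)>0$.
\end{enumerate}
\end{theorem}

After rescaling, (1) shows that any $N$ points of the unit torus have discrepancy at least $N^{1/10-\epsilon}$ with respect to the congruent copies of a fixed convex region, once $N$ is large.

\subsection{Connection to number theory}
L.~Moser asked whether a convex region of area $x$ can always be placed so as to cover $x+f(x)$ points of $\ZZ^2$, where $f(x)\to\infty$. Beck \cite{B2} proved this with $f(x)=x^{1/9}$, using the Diophantine properties of the square roots of integers. Arithmetic also replaces contraction in the work of Bilyk, Mastrianni and Steinerberger \cite{BMS} on spherical caps of a single radius, where the radius satisfies a condition of bad approximability. For an arbitrary point set and an arbitrary region no such information is available. Nevertheless, the two-sided form of Moser's statement remains true.

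\begin{corollary}\label{cor}
Let $Y$ be any subset of $\RR^2$, and let $K$ be a convex region of area $x\ge x_0(\epsilon)$. Then $K$ has a congruent copy $K'$ with
$$\big|\#(Y\cap K')-x\big|\ge x^{1/22-\epsilon}.$$
\end{corollary}

\begin{remark}
We do not claim that any of our exponents is optimal. They are all smaller than the exponent $1/4$ which holds with contractions. Our method also does not prescribe the sign of the error in Corollary \ref{cor}.
\end{remark}

\subsection{Structure of the paper}
We write $e(t)=e^{2\pi it}$, $\widehat f(\xi)=\int f(y)e(-\xi\cdot y)\,dy$, $\bn_\theta=(\cos\theta,\sin\theta)$, and $\|t\|$ for the distance from $t$ to $\ZZ$. Implied constants are absolute unless indicated otherwise. We put
$$w:=x/L\le L.$$
The width of $K$ in any direction lies between $w$ and $L$.

In Section 2 we draw two conclusions from the positivity of the pair correlation of $\cP$. If the radial spectrum of $\cP$ grows quickly at some scale, then it has no periodicity at that scale. If it has large mass, then a fixed proportion of the mass lies at frequencies $\tau$ with $\|L\tau\|$ small. In Section 3 we state Theorem \ref{main3}, which bounds $\FK$ from below at exactly those frequencies, and we prove some average estimates. Theorem \ref{main3} is the main geometric step. It is proved in Section 5 by means of the boundary integrals prepared in Section 4. In Section 6 these results are combined.

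\section{Pair correlations}
The simultaneous use of the positivity of a pair correlation and of its Fourier transform is familiar from Delsarte's method \cite{De} and from the Cassels--Montgomery inequality \cite[Chapter 5]{Mo}. The passage between distances and radial frequencies through the Bessel function $J_0$ is as in Mattila \cite{Ma}.

\subsection{The spectral measure}
Let $p_1,\ldots,p_N$ be the points of $\cP$ in $Q$. We define a measure on $[0,\infty)$ by
$$S:=\sum_{\xi\in N^{-1/2}\ZZ^2}\Big|\frac1N\sum_{j=1}^Ne(\xi\cdot p_j)\Big|^2\delta_{|\xi|},\qquad s(\rho):=S([0,\rho]).$$
Note that $S(\{0\})=1$. If $f$ is continuous and radial, and $f,\widehat f$ are $O((1+|\cdot|)^{-3})$, then Poisson summation gives
\begin{equation}\label{poisson}
\Gamma(f):=\frac1N\sum_{j=1}^N\sum_{p\in\cP}f(p-p_j)=\int\widehat f(\tau)\,dS(\tau).
\end{equation}
The functional $\Gamma$ is positive, and $\Gamma(f)\ge f(0)$ when $f\ge0$.

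Let $\psi\ne0$ be a radial Schwartz function with $\widehat\psi$ supported in $\{|\xi|\le1/2\}$, and put $k=|\psi|^2*(1+|\cdot|)^{-4}$. Then $k(y)\asymp(1+|y|)^{-4}$, and $\widehat k$ is bounded and supported in the unit disc. We write
$$k_\rho(y)=\rho^2k(\rho y),\qquad G_\rho(y)=\rho^2e^{-\pi\rho^2|y|^2},$$
and denote by $\omega_t$ the uniform probability measure on the circle $|y|=t$. Thus $\widehat{G_\rho}(\tau)=e^{-\pi\tau^2/\rho^2}$ and $\widehat{\omega_t}(\tau)=J_0(2\pi t\tau)$.

\begin{lemma}\label{doubling}
For $\rho>0$ and $A\ge1$, we have $s(\rho)\gg\rho^2$ and $s(A\rho)\ll A^2s(\rho)$.
\end{lemma}

\begin{proof}
By \eqref{poisson}, $\rho^2\ll\Gamma(k_\rho)\ll s(\rho)$. Since $G_{A\rho}\ll A^2k_\rho$ pointwise, we also have $s(A\rho)\ll\Gamma(G_{A\rho})\ll A^2\Gamma(k_\rho)$.
\end{proof}

The following weighted measure is adapted to distances of order $L$:
\begin{equation*}
dm(\tau):=(1+L\tau)^{-1/2}\,dS(\tau),\qquad q(\rho):=m([0,\rho]).
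\end{equation*}
Clearly $q\le s$. By Lemma \ref{doubling},
\begin{equation}\label{q-lower}
q(\rho)\gg L^{-1/2}\rho^{3/2}\qquad\text{if }L\rho\ge1.
\end{equation}

\subsection{Absence of periodicity}
Fix a smooth function $\chi:\RR\to[0,1]$ which is supported in $[1/4,2]$ and equals $1$ on $[1/2,1]$.

\begin{lemma}\label{refocus}
Let $\rho>0$, $B\ge1$ and $B/\rho\le|t|\le2L$. Then
$$\Big|\int\chi(\tau/\rho)e(t\tau)\,dS(\tau)\Big|\ll B\sqrt{L\rho}\;q(\rho/B).$$
\end{lemma}

\begin{proof}
We may assume $t>0$. The integral equals $\Gamma(f)$, where
$$f(y)=2\pi\int\chi(\tau/\rho)e(t\tau)J_0(2\pi\tau|y|)\,\tau\,d\tau.$$
Recall that $J_0(2\pi u)=\sum_\pm a_\pm(u)e(\pm u)$ for $u\ge0$, with $|a_\pm^{(j)}(u)|\ll_j(1+u)^{-1/2-j}$ (cf. \cite[Chapter VIII]{St}). Integration by parts gives
$$|f(y)|\ll\frac{\rho^2(1+\rho|y|)^{-1/2}}{(1+\rho\,||y|-t|)^{5}}\ll\frac{\rho^2(\rho t)^{-1/2}}{(1+\rho\,||y|-t|)^{4}}.$$
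Put $\rho'=\rho/B$, so that $t\rho'\ge1$. Integrating over an arc of length $1/\rho'$ around a point of the circle nearest to $y$, we get
$$(k_{\rho'}*\omega_t)(y)\gg\frac{\rho'}{t}\,(1+\rho'\,||y|-t|)^{-4}.$$
Hence $|f|\ll B\sqrt{\rho t}\,(k_{\rho'}*\omega_t)$. By positivity and \eqref{poisson},
$$|\Gamma(f)|\ll B\sqrt{\rho t}\int_{[0,\rho']}(1+t\tau)^{-1/2}\,dS(\tau).$$
As $1+t\tau\ge\frac t{2L}(1+L\tau)$, the lemma follows.
\end{proof}

\subsection{Recurrence of the spectrum}
We need a phase-shifted version of the trigonometric polynomials that occur in the theory of van der Corput sets (cf. \cite[Chapter 2]{Mo}).

\begin{lemma}\label{trig}
For $0<\delta<1/2$ there is a finite sum
$$U(u)=\sum_{j\ge1}a_j\cos(2\pi ju-\pi/4),\qquad a_j\ge0,$$
such that $U(u)\le-1$ whenever $\|u\|\ge\delta$.
\end{lemma}

\begin{proof}
Let $X=\{u\in\RR/\ZZ:\|u\|\ge\delta\}$. Suppose that no such sum is strictly negative on $X$. By the Hahn--Banach theorem there is a probability measure $\nu$ on $X$ with
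$$b_j:=\int\cos(2\pi ju-\pi/4)\,d\nu(u)\ge0\qquad(j\ge1).$$
For $|\zeta|<1$ we have
$$\sum_{j\ge1}b_j\zeta^j=\frac12\sum_\pm e^{\mp i\pi/4}\int\frac{\zeta e(\pm u)}{1-\zeta e(\pm u)}\,d\nu(u).$$
The right side is holomorphic off the arc $e(X)$, and in particular at $\zeta=1$. By Pringsheim's theorem, the series has radius of convergence greater than $1$. Its disc of convergence remains connected when the arc is removed, so the two sides define one entire function. This function vanishes at $0$ and tends to $-\cos(\pi/4)$ at infinity, contrary to Liouville's theorem.
\end{proof}

\begin{lemma}\label{bohr}
For $0<\delta<1/2$ there is $C(\delta)$ such that, for all $\rho>0$ and $\tau_*\ge C(\delta)/L$,
$$q(\rho)\ll_\delta q(\tau_*)+\int_{\{\tau>\tau_*,\ \|L\tau\|\le\delta\}}e^{-\pi\tau^2/\rho^2}\,dm(\tau).$$
\end{lemma}

\begin{proof}
For $u\ge0$ we have
$$\pi\sqrt j\,J_0(2\pi ju)=(1+u)^{-1/2}\cos(2\pi ju-\pi/4)+O_j\big((1+u)^{-3/2}\big).$$
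Take $U$ from Lemma \ref{trig}, and apply \eqref{poisson} to the nonnegative function $\sum_j\pi\sqrt j\,a_j\,G_\rho*\omega_{jL}$. For some $C'=C'(\delta)$ we obtain
$$0\le\int\Big(U(L\tau)+\frac{C'}{1+L\tau}\Big)e^{-\pi\tau^2/\rho^2}\,dm(\tau).$$
The bracket is $O_\delta(1)$, and it is at most $-1/2$ if $\|L\tau\|\ge\delta$ and $L\tau\ge2C'$. Thus the mass of $e^{-\pi\tau^2/\rho^2}dm$ on $\{\tau>\tau_*,\ \|L\tau\|>\delta\}$ is $O_\delta(1)$ times its mass on the complement. The total mass is at least $e^{-\pi}q(\rho)$, which proves the lemma with $C(\delta)=2C'$.
\end{proof}

\section{Converting to the Fourier setting}
Put
$$\Psi(\tau)=\Psi_K(\tau):=\frac1{2\pi}\int_0^{2\pi}|\FK(\tau\bn_\theta)|^2\,d\theta,\qquad\tau\in\RR.$$
Parseval's identity gives
\begin{equation}\label{parseval}
V:=D(\cP,K)^2=\int_{(0,\infty)}\Psi(\tau)\,dS(\tau).
\end{equation}
The function $\Psi$ may have zeros. The next theorem gives a set of frequencies, depending only on the diameter, on which it cannot be too small.

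\begin{theorem}\label{main3}
There are absolute constants $\delta\in(0,1/2)$ and $C_0\ge1$ with the following property. Let $K$ be a convex region, and let $\|L\tau\|\le\delta$.
\begin{enumerate}
\item If $w\tau\ge C_0$, then $\Psi(\tau)\gg\tau^{-4}$.
\item If $w\tau\ge C_0(L/w)^2$, then $\Psi(\tau)\gg\tau^{-4}\sqrt{w\tau}$.
\end{enumerate}
\end{theorem}

The rest of this section contains the other facts about $\Psi$ that we need. Let $g_\theta(t)$ be the length of the chord $K\cap\{y\cdot\bn_\theta=t\}$. This function is concave on its support, which is an interval of length $W(\theta)\in[w,L]$, and $\widehat{g_\theta}(\tau)=\FK(\tau\bn_\theta)$. The use of this concavity to estimate $\FK$ goes back at least to Podkorytov \cite{P}.

\subsection{Low frequencies}
\begin{lemma}\label{low}
There is an absolute constant $c_0>0$ such that, if $V\le c_0x$, then $w\gg1$ and $s(A/w)\ll A^2$ for all $A\ge1$.
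\end{lemma}

\begin{proof}
The width of $K$ perpendicular to a diameter is at most $2w$. So we may assume that $K\subset[-L/2,L/2]\times[-w,w]$. Put $\tau_0=1/(16w)$. If $0<\tau\le\tau_0$ and $|\cos\theta|\le w/L$, then $|\tau\bn_\theta\cdot y|\le1/8$ on $K$, and hence $|\FK(\tau\bn_\theta)|\ge x/2$. Therefore $\Psi(\tau)\gg x^2w/L=xw^2$ on $(0,\tau_0]$. By Lemma \ref{doubling} and \eqref{parseval},
$$cw^{-2}\le s(\tau_0)\le1+CV/(xw^2)$$
with absolute $c,C>0$. For $c_0=c/(2C)$ this gives $w\gg1$ and $s(\tau_0)\ll1$. Another application of Lemma \ref{doubling} completes the proof.
\end{proof}

\subsection{Averages over short intervals}
Let $\Phi(t)$ be the mean over $\theta$ of the area of $K\cap(K+t\bn_\theta)$. The Fourier transform of $\Phi(|y|)$ is $\Psi(|\xi|)$. Let $\overline W$ be the mean of $W(\theta)$, so that $2L/\pi\le\overline W\le L$. We claim that
\begin{equation}\label{covariogram}
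0\le\Phi(t)-(x-\overline Wt)\le Lt^2/w\qquad(t\ge0).
\end{equation}
Indeed, $\Phi(t)$ is the mean of
$$\int(g_\theta-t)_+=x-tW(\theta)+\int_{\operatorname{supp}g_\theta}(t-g_\theta)_+.$$
Since $\max g_\theta\ge w$, concavity shows that the part of the support on which $g_\theta<t$ has measure at most $Lt/w$. This proves the claim.

\begin{lemma}\label{short}
For $A\ge1$ there is $C(A)$ such that, if $w\rho\ge C(A)$ and $\rho/4\le\tau\le2\rho$, then
$$\frac A\rho\int_{|\tau'-\tau|\le\rho/(8A)}\Psi(\tau')\,d\tau'\gg L\rho^{-3}.$$
The implied constant does not depend on $A$.
\end{lemma}

\begin{proof}
Let $\phi\in C_c^\infty(0,\infty)$, and let $f$ be the Schwartz function with $\widehat f(\xi)=\phi(|\xi|/\rho)$. Then $\int f=0$. Away from the origin, the Fourier transform of $|y|$ is $-(4\pi^2)^{-1}|\xi|^{-3}$. Integrating \eqref{covariogram} against $f$, we therefore get
$$\int_0^\infty\Psi(\tau')\phi(\tau'/\rho)\,\tau'\,d\tau'=\frac{\overline W}{4\pi^2\rho}\int_0^\infty\frac{\phi(u)}{u^2}\,du+O_\phi\Big(\frac L{w\rho^2}\Big).$$
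Take $\phi(u)=\phi_0(8A(u-\tau/\rho))$, where $\phi_0\ge0$ is a fixed nonzero smooth function supported in $[-1,1]$. The main term is $\gg L/(A\rho)$, and the constant in the error term is bounded in terms of $A$ alone.
\end{proof}

\subsection{Second differences}
\begin{lemma}\label{wiener}
Let $L\rho\ge1$ and $b=1/(4\rho)$. There is a function $R$ supported in $[-2L,2L]$ such that
$$\widehat R(\tau)=16\sin^4(\pi b\tau)\Psi(\tau),\qquad\int|R(t)|\,dt\ll L\rho^{-3}.$$
\end{lemma}

\begin{proof}
Put $u_\theta(t)=g_\theta(t+b)-2g_\theta(t)+g_\theta(t-b)$, and let $R$ be the mean over $\theta$ of the autocorrelation of $u_\theta$. Its support and Fourier transform are as stated. We have $\int u_\theta=0$. By concavity, $u_\theta\le0$ except within distance $b$ of the two endpoints of the support of $g_\theta$. Hence
$$\int|u_\theta|=2\int(u_\theta)_+\le4\sqrt b\,\Big(\int u_\theta^2\Big)^{1/2}.$$
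Now use Plancherel's theorem and the inequality $1-J_0(2\pi u)\gg\min(1,u)^2$. We find
\begin{align*}
\int|R|&\ll b\int_0^\infty\min(1,b\tau)^4\,\Psi(\tau)\,d\tau\\
&\ll b^2\int_0^\infty\big(1-J_0(2\pi b\tau)\big)\Psi(\tau)\,\tau\,d\tau=\frac{b^2}{2\pi}\,(x-\Phi(b)).
\end{align*}
By \eqref{covariogram}, this is at most $Lb^3$.
\end{proof}

\section{Some boundary integrals}\label{boundary}
Since $\Psi_K(\tau)=\tau^{-4}\Psi_{\tau K}(1)$, it suffices to prove Theorem \ref{main3} for $\tau=1$. The quantities $L$, $w$ and $\Psi(1)$ are continuous in the Hausdorff metric. At the cost of halving $\delta$ and doubling $C_0$, we may thus assume in this section and the next that $\partial K$ is smooth and has positive curvature. No constant will depend on this assumption.

We first deal with regions that end in a sharp point.

\begin{lemma}\label{needle}
There is an absolute constant $t_0\in(0,1/4]$ with the following property. Suppose that $w\ge1$, and that all chords perpendicular to a diameter and within distance $1$ of one given endpoint are shorter than $t_0$. Then $\Psi(1)\gg1$.
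\end{lemma}

\begin{proof}
Choose coordinates $(u,v)$ in which the diameter is $[0,L]\times\{0\}$ and the given endpoint is the origin. Let $T(u)$ be the length of the vertical chord at $u$. Then $T$ is concave, $\max T\ge1$, and $|v|\le T(u)$ on $K$. Let $\ell\ge1$ be the first point with $T(\ell)=t_0$. Concavity gives
$$\int_0^\ell T\ge\frac{\ell t_0}2,\qquad T(u)\le t_0(1+u/\ell).$$
Fix $\phi\in C_c^\infty(-1/2,1/2)$ whose inverse Fourier transform is nonnegative, and at least $1$ on $[0,1]$. Put
$$h(u,v)=\int\phi(\xi)\,e\Big(\xi u/\ell+v\sqrt{1-\xi^2/\ell^2}\Big)\,d\xi.$$
For $u\ge0$ and $|v|\le(1+u/\ell)/4$ we have $|\partial_vh|\ll(1+u/\ell)^{-4}$. This is trivial for $u\le\ell$. For $u>\ell$ it follows by integration by parts, since the phase is $u/\ell$ times a function of $\xi$ with bounded derivatives whose first derivative is at least $1/2$. Consequently,
$$\Big|\int_Kh\Big|\ge\int_0^Lh(u,0)T(u)\,du-C\int_0^L\frac{T(u)^2\,du}{(1+u/\ell)^4}\ge\frac{\ell t_0}2-C\ell t_0^2.$$
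We fix $t_0$ so small that this is at least $\ell t_0/4$. On the other hand,
$$\Big|\int_Kh\Big|=\Big|\int\phi(\xi)\,\FK\Big(-\xi/\ell,-\sqrt{1-\xi^2/\ell^2}\Big)\,d\xi\Big|\ll\sqrt{\ell\,\Psi(1)}$$
by the Cauchy--Schwarz inequality. Hence $\Psi(1)\gg\ell\ge1$.
\end{proof}

From now on we fix the absolute constants
$$\eta=t_0/10,\qquad\gamma=t_0/100.$$

Let $\bz(\varphi)$ be the boundary point with outer normal $\bn_\varphi$, and let $r(\varphi)$ be the radius of curvature there. The depth of $\bz(\varphi)$ below the supporting line with normal $\bn_\theta$ is
$$d=d(\theta,\varphi):=(\bz(\theta)-\bz(\varphi))\cdot\bn_\theta\in[0,W(\theta)].$$
Since $\bz'(\varphi)=r(\varphi)\bn_{\varphi+\pi/2}$, we have
\begin{equation}\label{derivatives}
\partial_\varphi d=r(\varphi)\sin(\varphi-\theta),\qquad\partial_\theta d=-\int_\theta^\varphi r(\psi)\cos(\psi-\theta)\,d\psi.
\end{equation}
Put
$$F(\theta):=-4\pi^2\int_Ke\big((\bz(\theta)-y)\cdot\bn_\theta\big)\,dy,$$
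so that $|F(\theta)|=4\pi^2|\FK(\bn_\theta)|$. By the divergence theorem and \eqref{derivatives},
$$F(\theta)=-2\pi i\int_{-\pi/2}^{3\pi/2}e(d)\cos(\varphi-\theta)r(\varphi)\,d\varphi=-\int_{-\pi/2}^{3\pi/2}\cot(\varphi-\theta)\,\partial_\varphi\big(e(d)\big)\,d\varphi.$$
Let $|\theta|<\pi/2$. The function $1-e(d)$ vanishes to second order at $\varphi=\theta$, and $e(W(\theta))-e(d)$ does so at $\varphi=\theta+\pi$. We integrate by parts on the two halves of the range, using these primitives. The boundary terms cancel, and $F=F_1+F_2$, where
\begin{equation}\label{split}
F_1(\theta)=\int_{-\pi/2}^{\pi/2}\frac{1-e(d)}{\sin^2(\varphi-\theta)}\,d\varphi,\qquad
F_2(\theta)=\int_{\pi/2}^{3\pi/2}\frac{e(W(\theta))-e(d)}{\sin^2(\varphi-\theta)}\,d\varphi.
\end{equation}
The important feature is that the integrand of $F_1$ has nonnegative real part. If $|\theta|<\alpha<\pi/2$, then undoing the integration by parts on $[\pi-\alpha,\pi+\alpha]$ gives
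\begin{equation}\label{far}
\begin{aligned}
F_2(\theta)={}&-2\pi i\int_{\pi-\alpha}^{\pi+\alpha}e(d)\cos(\varphi-\theta)r(\varphi)\,d\varphi+\Big[e(d)\cot(\varphi-\theta)\Big]_{\varphi=\pi-\alpha}^{\varphi=\pi+\alpha}\\
&-\int_{\alpha<|\varphi-\pi|<\pi/2}\frac{e(d)}{\sin^2(\varphi-\theta)}\,d\varphi.
\end{aligned}
\end{equation}
Here the terms containing $e(W(\theta))$ have cancelled, because the cotangent has period $\pi$.

We now attach an angular scale to each direction. Let $l(\theta,\alpha)$ be the largest of the integrals of $r$ over the four intervals of length $\alpha$ that have $\theta$ or $\theta+\pi$ as an endpoint. Define $\beta(\theta)>0$ by
$$\beta(\theta)\,l(\theta,\beta(\theta))=\eta.$$
The solution is unique and depends continuously on $\theta$. Given a direction $\theta_0$ with $\beta=\beta(\theta_0)\le\pi/2-4\gamma$, we can rotate and reflect $K$ so that $\theta_0$ becomes $0$ or $\pi$, and
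\begin{equation}\label{standard}
\int_0^\beta r=\frac\eta\beta,\qquad\max\Big\{\int_{-\beta}^0r,\ \int_{\pi-\beta}^\pi r,\ \int_\pi^{\pi+\beta}r\Big\}\le\frac\eta\beta,\qquad\beta\le\frac\pi2-4\gamma.
\end{equation}
This does not change $\Psi$. We then say that $K$ is in \emph{standard position} for $\theta_0$.

\begin{lemma}\label{near}
Assume \eqref{standard}. Then for $0<\sigma\le\gamma$,
$$\int_{-\sigma\beta}^0\operatorname{Re}F_1(\theta)\,d\theta\gg\sigma^3.$$
\end{lemma}

\begin{proof}
Fix $\varphi\in[\beta,(1+\gamma)\beta]$, and put $\Lambda=\int_0^\varphi r\ge\eta/\beta$. For $\theta\in[-\sigma\beta,0]$ we have $\varphi-\theta\le(1+2\gamma)\beta\le\pi/2-\gamma/2$. By \eqref{derivatives} and \eqref{standard},
$$\Lambda\sin(\gamma/2)\le-\partial_\theta d\le2\Lambda.$$
Thus $d(\cdot,\varphi)$ runs monotonically through an interval of length $y\gg\Lambda\sigma\beta\gg\sigma$. A change of variable gives
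$$\int_{-\sigma\beta}^0(1-\cos2\pi d)\,d\theta\gg\frac{y\min(1,y^2)}\Lambda\gg\sigma^3\beta.$$Now use $\sin^2(\varphi-\theta)\le4\beta^2$ and integrate over $\varphi$. All other values of $\varphi$ contribute nonnegatively to $\operatorname{Re}F_1$.
\end{proof}

\section{Proof of Theorem \ref{main3}}
It remains to prevent $F_2$ from cancelling $F_1$. There are two ways of doing this. The first applies when the opposite side of $K$ is far enough away to oscillate as $\theta$ varies.

\begin{lemma}\label{oscillation}
There is an absolute constant $\kappa\in(0,1/2)$ with the following property. Assume \eqref{standard}, and put
$$\Delta=(\kappa\beta)^{-2},\qquad\cN=\{\varphi\in(\pi/2,3\pi/2):|\bz(\varphi)-\bz(0)|<2\Delta\}.$$
If
\begin{equation}\label{criterion}
\int_\cN\frac{d\varphi}{\sin^2\varphi}\le\frac\kappa\beta,
\end{equation}
then $\Psi(1)\gg1/\beta$.
\end{lemma}

\begin{proof}
Let $I=[-\gamma\beta,0]$. Write
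$$d(\theta,\varphi)=d(\theta,0)+(\bz(0)-\bz(\varphi))\cdot\bn_\theta.$$
By \eqref{derivatives} and \eqref{standard}, the function $e(d(\theta,0))$ has variation $O(1)$ on $I$. Van der Corput's lemma \cite[Chapter VIII]{St} gives $\int_Je(v\cdot\bn_\theta)\,d\theta\ll|v|^{-1/2}$ for every $v\ne0$ and every interval $J\subset I$. Hence, if $|\bz(\varphi)-\bz(0)|\ge\Delta$, then
\begin{equation}\label{vdc}
\Big|\int_Ie(d(\theta,\varphi))a(\theta)\,d\theta\Big|\ll\kappa\beta\,\big(\sup\nolimits_I|a|+\operatorname{Var}_Ia\big)
\end{equation}
for every smooth function $a$.

The set $\cN$ is open, so \eqref{criterion} forces $\pi\notin\cN$. As $\eta/\beta\le\Delta$, the estimate \eqref{vdc} applies whenever $|\varphi-\pi|\le\beta$. We now integrate \eqref{far}, with $\alpha=\beta$, over $I$.

The first term contributes $O(\kappa)$, since $\int_{\pi-\beta}^{\pi+\beta}r\le2\eta/\beta$. So does the second, since $\cot(\pi\pm\beta-\theta)$ is monotone and $O(1/\beta)$ on $I$. In the third term, the supremum and the variation of $\sin^{-2}(\varphi-\theta)$ on $I$ are $O(\sin^{-2}\varphi)$. Thus the values $\varphi\notin\cN$ contribute $O(\kappa\beta\cot\beta)=O(\kappa)$ by \eqref{vdc}, and the values $\varphi\in\cN$ contribute $O(\kappa)$ by \eqref{criterion}.

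We have shown that $\int_IF_2\ll\kappa$. If $\kappa$ is small enough, Lemma \ref{near} with $\sigma=\gamma$ yields $\int_I|F|\gg1$. The Cauchy--Schwarz inequality then gives $\Psi(1)\gg1/\beta$.
\end{proof}

The second way applies when $K$ is about as flat at an end of a diameter as a disc would be. This is the only place where the condition on $\|L\|$ is needed. We call $\theta_0$ a \emph{diameter direction} if $\bz(\theta_0)-\bz(\theta_0+\pi)=L\bn_{\theta_0}$.

\begin{lemma}\label{resonance}
For each $C_1\ge1$ there is $\delta=\delta(C_1)\in(0,1/2)$ with the following property. If $K$ is in standard position for a diameter direction, $L\beta^2\le C_1$ and $\|L\|\le\delta$, then $\Psi(1)\gg_{C_1}1/\beta$.
\end{lemma}

\begin{proof}
Let $0<\sigma\le\gamma$ and $\theta\in I=[-\sigma\beta,0]$. Let $n$ be the integer nearest to $L$, and put $y=n-W(\theta)$. Since $L\cos\theta\le W(\theta)\le L$, we have
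$$-\delta\le y\le\delta+C_1\sigma^2.$$
We may assume that the right side is at most $1/4$. Put $d'=W(\theta)-d\ge0$. The real part of the numerator of $F_2$ in \eqref{split} is
\begin{equation}\label{numerator}
\cos2\pi y-\cos2\pi(y+d')=2\sin(\pi d')\sin\big(\pi(2y+d')\big).
\end{equation}

Suppose first that $|\varphi-\pi|\le\beta$. By \eqref{derivatives}, $d'$ is the integral of $r(\psi)|\sin(\psi-\theta)|$ over the interval between $\theta+\pi$ and $\varphi$. So $d'\le4\eta\le1/4$, and \eqref{numerator} is at least $-4\pi^2\delta d'$. Moreover, by Fubini's theorem,
$$\int_{\pi-\beta}^{\pi+\beta}\frac{d'\,d\varphi}{\sin^2(\varphi-\theta)}\le\int_{\pi-\beta}^{\pi+\beta}r(\psi)\,|\sin(\psi-\theta)\cot(\psi-\theta)|\,d\psi\le\frac{2\eta}\beta.$$
For the remaining $\varphi$, we use that \eqref{numerator} is at least $-2\pi^2y^2$, and that the integral of $\sin^{-2}(\varphi-\theta)$ over these $\varphi$ is $O(1/\beta)$. Altogether,
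$$\operatorname{Re}F_2(\theta)\ge-C(\delta+C_1^2\sigma^4)/\beta\qquad(\theta\in I).$$
By Lemma \ref{near}, there are absolute $c,C>0$ such that
$$\int_I\operatorname{Re}F\ge c\sigma^3-C\sigma(\delta+C_1^2\sigma^4).$$
We choose first $\sigma$ and then $\delta$, depending only on $C_1$, so that this is at least $c\sigma^3/2$. The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Recall that $\tau=1$. Fix a diameter direction $\theta_0$.

\textbf{Step 1.} We show that there is an absolute $\delta$ such that
\begin{equation}\label{diameter}
\Psi(1)\gg1/\beta(\theta_0)\qquad\text{if }\beta(\theta_0)\le\pi/2-4\gamma\text{ and }\|L\|\le\delta.
\end{equation}
In any standard position, every $\varphi\in\cN$ satisfies
\begin{equation}\label{support}
(\bz(\pi)-\bz(0))\cdot\bn_\varphi\le(\bz(\varphi)-\bz(0))\cdot\bn_\varphi<2\Delta.
\end{equation}
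In standard position for $\theta_0$, this reads $|\cos\varphi|<2\Delta/L=2/(\kappa^2L\beta^2)$. If $L\beta^2$ is large, it follows that the left side of \eqref{criterion} is $O(1/(\kappa^2L\beta^2))$. The right side is at least $\kappa/2$. So there is an absolute constant $C_1$ such that Lemma \ref{oscillation} applies when $L\beta^2>C_1$. When $L\beta^2\le C_1$, we apply Lemma \ref{resonance}. This proves \eqref{diameter}.

\textbf{Step 2.} We prove (1). By Step 1, we may assume that $\beta(\theta_0)>\alpha:=\pi/2-4\gamma$. Then the points $\bz(\theta_0\pm\alpha)$ lie within distance $\eta/\alpha\le\eta$ of $\bz(\theta_0)$. Use the coordinates of Lemma \ref{needle}, with origin $\bz(\theta_0)$. The supporting lines at these two points show that
$$|v|\cos4\gamma-u\sin4\gamma\le\eta\qquad\text{on }K.$$
Hence $|v|\le2\eta+5\gamma u$ on $K$, and the chords with $u\le1$ have length at most $4\eta+10\gamma<t_0$. Lemma \ref{needle} gives $\Psi(1)\gg1$.

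\textbf{Step 3.} We prove (2). Put $\beta_1=2/(\kappa\sqrt w)$. If $C_0$ is large, then $\beta_1\le\pi/2-4\gamma$. By Step 1, we may assume that $\beta(\theta_0)>\beta_1$. The perimeter of $K$ is at least $2L$, so by averaging there is $\theta$ with
$$\beta_1\,l(\theta,\beta_1)\ge\beta_1^2L/\pi>\eta.$$
For this $\theta$ we have $\beta(\theta)<\beta_1$. By continuity, some direction $\theta_1$ satisfies $\beta(\theta_1)=\beta_1$.

Put $K$ in standard position for $\theta_1$. Then $2\Delta=w/2$. For $\varphi\in\cN$, it follows from \eqref{support} that
$$w\le(\bz(0)-\bz(\pi))\cdot\bn_0\le L|\bn_0+\bn_\varphi|+2\Delta\le L|\varphi-\pi|+w/2.$$
Thus the left side of \eqref{criterion} is at most $2\cot(w/(2L))\le4L/w$. The right side equals $\kappa^2\sqrt w/2$. So \eqref{criterion} holds if $w\ge64\kappa^{-4}(L/w)^2$, and Lemma \ref{oscillation} gives $\Psi(1)\gg\sqrt w$.
\end{proof}

\section{Proof of main theorems}
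We compare $q(\rho_1)$ with a constant, for a suitable frequency $\rho_1$. The two propositions below treat the two alternatives.

\begin{proposition}\label{heavy}
Assume $V\le c_0x$, and let $\rho_1>0$.
\begin{enumerate}
\item There is an absolute constant $M$ such that $q(\rho_1)\ge M$ implies $V\gg\sqrt L\,\rho_1^{-7/2}$.
\item There is $M(E)$ such that $L/w\le E$ and $q(\rho_1)\ge M(E)$ imply $V\gg\sqrt x\,\rho_1^{-3}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Take $\delta,C_0$ from Theorem \ref{main3} and $C(\delta)$ from Lemma \ref{bohr}. Put
$$\tau_*=\max\{C_0,C(\delta)\}/w,\qquad\Omega=\{\tau>\tau_*:\|L\tau\|\le\delta\}.$$
Lemma \ref{low} gives $q(\tau_*)\le s(\tau_*)\ll1$. If $M$ is large enough, Lemma \ref{bohr} shows that $\int_\Omega e^{-\pi\tau^2/\rho_1^2}\,dm\gg1$. By \eqref{parseval} and Theorem \ref{main3}(1),
$$V\gg\int_\Omega\tau^{-4}\sqrt{L\tau}\,dm(\tau)\gg\sqrt L\,\rho_1^{-7/2}\int_\Omega e^{-\pi\tau^2/\rho_1^2}\,dm(\tau)\gg\sqrt L\,\rho_1^{-7/2}.$$
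For (2), replace $C_0$ by $C_0E^2$ in the definition of $\tau_*$, and use Theorem \ref{main3}(2). The first integrand then becomes $\tau^{-4}\sqrt{w\tau}\sqrt{L\tau}=\sqrt x\,\tau^{-3}$.
\end{proof}

\begin{proposition}\label{light}
Let $1<\lambda<3/2$ and $M\ge1$. There is $C(\lambda)\ge1$ such that, if $w\rho_1\ge C(\lambda)$ and $q(\rho_1)\le M$, then
$$V\gg_{\lambda,M}L\,\big(L\rho_1^{-2\lambda}\big)^{-1/(3-2\lambda)}.$$
\end{proposition}

\begin{proof}
\textbf{Step 1.} We select a frequency at which $q$ grows quickly. Let $B\ge2$ be a power of $2$, to be chosen in terms of $\lambda$. Let $j\ge0$ be the least integer such that $\rho=2^j\rho_1$ satisfies
$$q(\rho)\ge B^\lambda M\,2^{\lambda j}.$$
It exists by \eqref{q-lower}, because $\lambda<3/2$, and it is positive because $q(\rho_1)\le M$. By minimality,
\begin{equation}\label{growth}
q(\rho/2)\le q(\rho)/2,\qquad q(\rho/B)\le B^{-\lambda}q(\rho).
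\end{equation}
If $\rho/B<\rho_1$, the second inequality follows instead from $q(\rho/B)\le M$. Minimality and \eqref{q-lower} also give $L^{-1/2}\rho^{3/2}\ll q(\rho/2)\le B^\lambda M(\rho/\rho_1)^\lambda$, that is,
\begin{equation}\label{rho-upper}
\rho\ll_{\lambda,B,M}\big(L\rho_1^{-2\lambda}\big)^{1/(3-2\lambda)}.
\end{equation}

\textbf{Step 2.} We show that $V\gg L/\rho$. Put
$$Z(t)=\int\chi(\tau/\rho)e(-t\tau)\,dS(\tau).$$
Then $|Z(t)|\le Z(0)$. By \eqref{growth} and \eqref{q-lower},
\begin{equation}\label{mass}
Z(0)\gg\sqrt{L\rho}\,\big(q(\rho)-q(\rho/2)\big)\gg\sqrt{L\rho}\,q(\rho)\gg\rho^2.
\end{equation}
Together with Lemma \ref{refocus} and \eqref{growth}, this implies
\begin{equation}\label{decay}
|Z(t)|\ll B^{1-\lambda}Z(0)\qquad(B/\rho\le|t|\le2L).
\end{equation}

Take $R$ from Lemma \ref{wiener}. For a parameter $A\ge B$, let $\vartheta(t)=(1-\rho|t|/A)_+$. Since $0\le\widehat R\le16\Psi$, we get from \eqref{parseval} that
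\begin{align*}
16V&\ge\int\widehat R(\tau)\chi(\tau/\rho)\,dS(\tau)=\int R(t)Z(t)\,dt\\
&=\int(\widehat R*\widehat\vartheta)(\tau)\chi(\tau/\rho)\,dS(\tau)+\int R(t)(1-\vartheta(t))Z(t)\,dt.
\end{align*}
The Fej\'er kernel $\widehat\vartheta$ is nonnegative, and it is $\gg A/\rho$ on $[-\rho/(8A),\rho/(8A)]$. Also $\widehat R\gg\Psi$ on $[\rho/8,3\rho]$. By Lemma \ref{short}, the first term is $\gg L\rho^{-3}Z(0)$, provided that $w\rho\ge C(A)$. In the second term we use $1-\vartheta(t)\le B/A$ for $|t|\le B/\rho$, and \eqref{decay} for the other $t$ in the support of $R$. In view of Lemma \ref{wiener}, we obtain
$$16V\ge\big(c-CB/A-CB^{1-\lambda}\big)L\rho^{-3}Z(0)$$
with absolute $c,C>0$. Choose first $B$ and then $A$, in terms of $\lambda$, so that the bracket is at least $c/2$, and take $C(\lambda)=\max\{1,C(A)\}$. Then \eqref{mass} gives $V\gg L/\rho$, and the proposition follows from \eqref{rho-upper}.
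\end{proof}

In the next two proofs we may assume that $V\le c_0x$, since otherwise the conclusions are clear. Then $w\gg1$ by Lemma \ref{low}. We also have $L\ge\sqrt x$. So if $\rho_1$ is a fixed positive power of $L$, the condition $w\rho_1\ge C(\lambda)$ holds for all large $x$.

\begin{proof}[Proof of Theorem \ref{main1}]
Put $\rho_1=L^{1/11}$, and take $M\ge1$ from Proposition \ref{heavy}(1). If $q(\rho_1)\ge M$, then $V\gg L^{1/2-7/22}=L^{2/11}$. Otherwise Proposition \ref{light} gives
$$V\gg_\lambda L^{1-(1-2\lambda/11)/(3-2\lambda)},$$
and this exponent tends to $2/11$ as $\lambda\to1$. Hence $V\gg_\epsilon x^{1/11-\epsilon}$ in both cases. Since $D(\cP,K)=\sqrt V$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
We treat the two statements in turn.
\begin{enumerate}
\item \textbf{Case $L^2\le Ex$.} Here $L/w\le E$ and $L\asymp_E\sqrt x$. Put $\rho_1=L^{1/5}$. If $q(\rho_1)\ge M(E)$, then $V\gg_EL^{2/5}$ by Proposition \ref{heavy}(2). Otherwise Proposition \ref{light} gives
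$$V\gg_{\lambda,E}L^{1-(1-2\lambda/5)/(3-2\lambda)},$$
and this exponent tends to $2/5$ as $\lambda\to1$. Thus $V\gg_{\epsilon,E}x^{1/5-\epsilon}$.

\item \textbf{Case of at most $H$ points in each unit disc.} By \eqref{poisson},
$$s(\rho)\ll\Gamma(G_\rho)\ll H\rho^2\qquad(\rho\ge1).$$
Put $\rho_1=L^{1/3}$. Summing over dyadic intervals, we get
$$q(\rho_1)\ll H+HL^{-1/2}\rho_1^{3/2}\ll H.$$
Proposition \ref{light} with $\lambda=5/4$ now gives $V\gg_HL\,(L^{1/6})^{-2}=L^{2/3}\ge x^{1/3}$.\qedhere
\end{enumerate}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $D_\infty$ be the supremum of $|\#(Y\cap K')-x|$ over the congruent copies $K'$ of $K$. We may assume that $D_\infty\le x/2$. Since $K$ contains a disc, the number of points of $Y$ in a unit disc is then bounded. Let $N=\#(Y\cap[0,T)^2)$. Averaging over translates of $K$ shows that $1/3\le N/T^2\le2$ for all large $T$.

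Extend $Y\cap[0,T)^2$ periodically. A copy of $K$ lying inside one period square contains $x$ points up to an error of at most $D_\infty$. The other copies form a proportion $O(L/T)$ of all copies, and the number of points in them is bounded independently of $T$. So the variance of the number of points in a random copy is at most $D_\infty^2+o(1)$ as $T\to\infty$.

After a dilation by $\sqrt N/T$, this variance equals $D(\cP,\widetilde K)^2$ for a configuration $\cP$ and a convex region $\widetilde K$ of area at least $x/3$. Theorem \ref{main1} gives $D_\infty\ge(x/3)^{1/22-\epsilon/2}$ for small $\epsilon$. This exceeds $x^{1/22-\epsilon}$ when $x$ is large.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B1} J. Beck, \emph{Irregularities of distribution. I}, Acta Math. \textbf{159} (1987), 1--49.

\bibitem{B2} J. Beck, \emph{On a lattice point problem of L. Moser. I, II}, Combinatorica \textbf{8} (1988), 21--47, 159--176.

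\bibitem{BC} J. Beck and W. W. L. Chen, \emph{Irregularities of distribution}, Cambridge Tracts in Mathematics 89, Cambridge University Press, 1987.

\bibitem{BMS} D. Bilyk, M. Mastrianni and S. Steinerberger, \emph{Single radius spherical cap discrepancy via gegenbadly approximable numbers}, Adv. Math. \textbf{452} (2024).

\bibitem{BT} L. Brandolini and G. Travaglini, \emph{Irregularities of distribution and geometry of planar convex sets}, Adv. Math. \textbf{396} (2022).

\bibitem{De} P. Delsarte, \emph{An algebraic approach to the association schemes of coding theory}, Philips Res. Rep. Suppl. \textbf{10} (1973).

\bibitem{Ma} P. Mattila, \emph{Spherical averages of Fourier transforms of measures with finite energy; dimension of intersections and distance sets}, Mathematika \textbf{34} (1987), 207--228.

\bibitem{Mo} H. L. Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS Regional Conference Series in Mathematics 84, American Mathematical Society, 1994.

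\bibitem{P} A. N. Podkorytov, \emph{On the asymptotics of the Fourier transform on a convex curve}, Vestnik Leningrad Univ. Math. \textbf{24} (1991), 57--65.

\bibitem{S} W. M. Schmidt, \emph{Irregularities of distribution. IV}, Invent. Math. \textbf{7} (1969), 55--82.

\bibitem{St} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\end{thebibliography}

\end{document}
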